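\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\def\eps{\varepsilon}
\def\R{\mathbb{R}}
\def\one{\mathbf{1}}
\def\dd{\,\mathrm{d}}
\def\Div{\operatorname{div}}

\begin{document}

\title{The Sharp-interface Limit of the Phase-field Bending Energy
for Planar Membranes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the phase-field bending energy that drives diffuse interface models
of membrane--fluid interaction. Its $\Gamma$-limit is known at smooth shapes,
but has not been identified at general shapes with self-contact, even in the
plane. We solve this problem in two dimensions for the cosine double-well
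potential. We first prove that every sequence of bounded energy has a
subsequence converging to a finite family of closed immersed $H^2$ curves.
Then we show that the $\Gamma$-limit, on the whole of $L^1$, is the least
elastic energy of such a family. The proof uses all the higher conservation
laws of the sine-Gordon equation. Finally, we prove that this description is
false for the standard quartic potential, whose $\Gamma$-limit is finite at a
shape that no family of regular $C^1$ curves can bound. The sharp-interface
limit therefore depends on the potential.
\end{abstract}

\section{Introduction}

The shape of a lipid vesicle is selected by the bending of its membrane. The
simplest form of the Canham--Helfrich energy is the integral of the squared
mean curvature, with prescribed volume and area. For a planar vesicle it is
Euler's elastic energy $\frac12\int\kappa^2\dd s$. The phase-field method
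\cite{DLRW,DLW} replaces the membrane by a layer of width $\eps$, across which
a function $\phi$ passes from $-1$ to $1$. Bending energy and area become
\[
W_\eps(\phi)=\frac1{2\eps}\int_\Omega\Big(-\eps\Delta\phi+\frac{f(\phi)}\eps\Big)^2\dd x,
\qquad
B_\eps(\phi)=\int_\Omega\Big(\frac\eps2|\nabla\phi|^2+\frac{F(\phi)}\eps\Big)\dd x,
\]
where $F$ is a double-well potential and $f=F'$. We write
\begin{equation}\label{E}
E_\eps=W_\eps+\eta B_\eps .
\end{equation}
For $\eta<0$ this is the functionalized Cahn--Hilliard energy.

Coupling these energies to the Navier--Stokes equations gives the
membrane--fluid systems of \cite{DLL,WX,WY}. In particular, Wu and Yang
\cite{WY} obtained global weak solutions of the system driven by \eqref{E}
from its energy law. Such solutions continue after the membrane touches
itself, which is a main reason for using a phase field. To interpret them one
must know which shapes arise as limits of functions with bounded energy, and
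what energy these shapes carry. This is the problem of finding the
$\Gamma$-limit of $E_\eps$.

The problem goes back to De Giorgi \cite{DG}, who used the potential
$1-\cos u$ and a slightly different functional (see \cite{BFP}). Bellettini
and Paolini \cite{BP} proved the upper bound for \eqref{E} at smooth sets.
R\"oger and Sch\"atzle \cite{RS} proved the matching lower bound in dimensions
two and three; see also \cite{NT} for the plane and \cite{FL} for the gradient
flow of smooth surfaces. At nonsmooth sets a new effect appears. The
Allen--Cahn equation has saddle solutions, so diffuse interfaces can cross at
no cost. Hence the limit is not the relaxed elastic energy of embedded curves
studied in \cite{BDP}. We refer to \cite{BMO,ERR,Mu,Zw} for this phenomenon
and for the question it raises. As far as we know, a $\Gamma$-limit on all of
$L^1$ has been identified only for modified functionals that penalize
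crossings, as in \cite{Mu}.

The natural candidate in the plane is the elastic energy of \emph{immersed}
curves. The difficulty is the lower bound. The limit obtained in \cite{RS} is
an integral varifold with square integrable curvature, and its junctions need
only be balanced. Six rays whose directions add up to zero are balanced, but
in general they do not form three lines.

In this paper we show that the candidate is correct for one potential and
wrong for another. For the cosine potential, limits of bounded energy are
finite families of closed immersed curves (see Theorem \ref{thm:lower}). This
determines the $\Gamma$-limit at every set (see Theorem \ref{thm:gamma}) and
gives the convergence of minimizers. For the quartic potential of
\cite{DLW,WY}, we show that the Allen--Cahn equation has an entire solution
with six ends that do not form three lines. The $\Gamma$-limit is then finite
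at a set where the candidate is infinite (see Theorem \ref{thm:quartic}).

The closest earlier results concern exact solutions. Liu and Wei \cite{LW}
classified the solutions of the elliptic sine-Gordon equation with finite
Morse index and found that their ends come in opposite pairs. Chodosh and
Mantoulidis \cite{CM} used this to show that limits of critical points with
bounded energy and index are unions of closed geodesics. The idea that the
cosine potential forces this pairing is theirs. In our setting the equation
holds only up to an $L^2$ error and no index bound is available, so we do not
use the classification. We show that each higher conservation law yields one
Fourier mode of a transport equation in position and direction, and that the
characteristics of this equation are the required curves. The lift to position
and direction is in the spirit of Hutchinson's curvature varifolds \cite{Hu}.
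For the quartic potential we start from the solutions glued in \cite{KLPW} and
detect an exponentially small deflection of their ends. It is caused by the
internal mode of the kink, which is known in physics to make $\phi^4$
collisions inelastic \cite{CSW}.

Some questions are left open. Our results are two dimensional and concern the
energy, not the limit of the flow. For the quartic potential we disprove the
natural formula but do not give a replacement. A replacement would seem to
require knowing which directions occur as ends of entire solutions.

The paper is arranged as follows. Section 2 contains the notation and the main
results. In Section 3 we prove compactness and the lower bound, and in Section
4 we construct recovery sequences. Section 5 treats the quartic potential. The
conservation laws are derived in the appendix.

\section{Main Results}

\subsection{Preliminaries}

We work on the flat torus $\Omega=\R^2/\mathbb Z^2$ and set $E_\eps=+\infty$
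outside $H^2(\Omega)$. We consider two potentials:
\begin{itemize}
\item[(A1)] $F(s)=\pi^{-2}(1+\cos\pi s)$ for $|s|\le\frac54$. Moreover, $F$ is
smooth and even, $F''\ge\frac12$ for $|s|\ge\frac34$, and $F''$ is constant
for $|s|\ge2$.
\item[(A2)] $F(s)=\frac14(s^2-1)^2$.
\end{itemize}
Let $H$ be the odd solution of $H'=\sqrt{2F(H)}$ with values in $(-1,1)$, and
put $\sigma=\int_\R (H')^2$. Thus $H(z)=\frac4\pi\arctan e^z-1$ under (A1),
and $H(z)=\tanh(z/\sqrt2)$ under (A2). We identify an angle $\vartheta\in S^1$
with $n=(\cos\vartheta,\sin\vartheta)$ and write
$\tau=(-\sin\vartheta,\cos\vartheta)$. A \emph{kink} is a function
$x\mapsto H(n\cdot x+z)$. For a function $u$ we set
\[
e(u)=\tfrac12|\nabla u|^2+F(u),\quad g(u)=-\Delta u+f(u),\quad
T(u)=e(u)I-\nabla u\otimes\nabla u,
\]
so that $\Div T(u)=g(u)\nabla u$. On a kink, $T=(H')^2\,\tau\otimes\tau$. An
\emph{entire solution} is a function $u:\R^2\to[-1,1]$ with $g(u)=0$. We
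recall two known results.

\begin{lemma}[\cite{Mo,CGS}]\label{modica}
Every entire solution satisfies $|\nabla u|^2\le2F(u)$. If equality holds at a
point where $|u|<1$, then $u$ is a kink.
\end{lemma}

\begin{lemma}[{\cite[Sections 4, 7 and 8]{AK}, \cite[4.2.25]{Fe}}]\label{currents}
Let $S$ be a $1$-current on a flat torus, with finite mass and no boundary.
\begin{itemize}
\item[(1)] For each coordinate $x_i$, there is a countably $1$-rectifiable set
that contains the atoms of almost every slice $\langle S,x_i,t\rangle$. If the
mass of $S$ is concentrated on a countably $1$-rectifiable set, then $S$ is
rectifiable.
\item[(2)] If $S$ is rectifiable with integer multiplicity, it is a countable
sum of closed Lipschitz curves whose lengths add up to the mass of $S$.
\end{itemize}
\end{lemma}

\begin{definition}
A \emph{system} $\Gamma$ is a finite, possibly empty, family of closed $H^2$
curves $\gamma_j$ in $\Omega$, parametrized by arclength. The curves may cross
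and overlap. We write $\int_\Gamma=\sum_j\int_{\gamma_j}$ and denote the total
length by $|\Gamma|$. The system \emph{bounds} a set $D$ of finite perimeter if
the reduced boundary of $D$ agrees $\mathcal H^1$-a.e.\ with the set of points
that $\Gamma$ covers an odd number of times.
\end{definition}

\begin{definition}
An entire solution has \emph{ends} $e_1,\dots,e_{2k}$, where the $e_j$ are
distinct unit vectors, if there are $c>0$ and $b_j\in\R$ with the following
property. In the sector of points whose direction is closest to $e_j$, the
difference $u-H(\pm e_j^\perp\cdot x+b_j)$ and its derivatives are
$O(e^{-c|x|})$.
\end{definition}

The exponential rate is automatic for the multiple-end solutions in the
literature, see \cite{DKP}.

\subsection{Statement of main results}

We begin with the structure of sequences of bounded energy.

\begin{theorem}[Compactness and lower bound]\label{thm:lower}
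Assume (A1). Let $\eps\to0$ and $W_\eps(\phi_\eps)+B_\eps(\phi_\eps)\le C$.
Then there are a subsequence, a set $D$ and a system $\Gamma$ bounding $D$ such
that $\phi_\eps\to2\one_D-1$ in $L^1(\Omega)$,
\[
\int_\Omega\Big(\frac\eps2|\nabla\phi_\eps|^2+\frac{F(\phi_\eps)}\eps\Big)\rho\dd x
\to\sigma\int_\Gamma\rho\dd s\quad\forall\,\rho\in C(\Omega),
\]
and
\[
\liminf_{\eps\to0}W_\eps(\phi_\eps)\ge\frac\sigma2\int_\Gamma\kappa^2\dd s .
\]
\end{theorem}

For $\eta>0$ we define
\[
\mathcal E(2\one_D-1)=\inf\Big\{\sigma\int_\Gamma\Big(\frac{\kappa^2}2+\eta\Big)\dd s:\
\Gamma\text{ bounds }D\Big\}.
\]
We set $\mathcal E=+\infty$ if no such system exists, and also at functions
that are not of the form $2\one_D-1$.

\begin{theorem}[$\Gamma$-limit]\label{thm:gamma}
Assume (A1). If $\Gamma$ bounds $D$, there are $\phi_\eps\to2\one_D-1$ in
$L^1(\Omega)$ with
\begin{equation}\label{recov}
B_\eps(\phi_\eps)\to\sigma|\Gamma|,\qquad
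W_\eps(\phi_\eps)\to\frac\sigma2\int_\Gamma\kappa^2\dd s .
\end{equation}
Consequently, for every $\eta>0$, the functionals $E_\eps$ $\Gamma$-converge to
$\mathcal E$ on all of $L^1(\Omega)$.
\end{theorem}

Since the two terms converge separately, the penalized vesicle energy of
\cite{DLRW} is covered for either sign of $\eta$.

\begin{corollary}[Convergence of minimizers]\label{cor}
Assume (A1). Let $\eta,A_0,B_0\in\R$ and $M_1,M_2>0$, and let $\phi_\eps$
minimize
\[
E_\eps(\phi)+\frac{M_1}2\Big(\int_\Omega\phi\dd x-A_0\Big)^2
+\frac{M_2}2\big(B_\eps(\phi)-B_0\big)^2 .
\]
Then a subsequence converges, in the sense of Theorem \ref{thm:lower}, to a
minimizer of
\[
\sigma\int_\Gamma\Big(\frac{\kappa^2}2+\eta\Big)\dd s
+\frac{M_1}2\big(2|D|-1-A_0\big)^2+\frac{M_2}2\big(\sigma|\Gamma|-B_0\big)^2
\]
among all pairs $(D,\Gamma)$ in which $\Gamma$ bounds $D$.
\end{corollary}

\begin{remark}
Theorem \ref{thm:lower} needs only the energy bound. For $\eta>0$ it therefore
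applies, at every time, to solutions of a planar membrane--fluid system that
satisfy the energy inequality with bounded initial energy. For critical points
of $B_\eps$ it gives a union of closed geodesics. On the flat torus, this
removes the Morse index bound from the result of \cite{CM} quoted above.
\end{remark}

Our last result shows that assumption (A1) is not a technical convenience.

\begin{theorem}[The quartic potential]\label{thm:quartic}
Assume (A2).
\begin{itemize}
\item[(a)] The equation $\Delta u=u^3-u$ has an entire solution with six ends,
among which is a vector $e$ such that $-e$ is not an end.
\item[(b)] For $\eta>0$ we have $\Gamma\text{-}\limsup E_\eps\le\mathcal E$.
There is a set $D$ at which $\Gamma\text{-}\limsup E_\eps$ is finite, although
no finite family of closed regular $C^1$ curves bounds $D$. In particular,
$\mathcal E(2\one_D-1)=+\infty$.
\end{itemize}
\end{theorem}

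\section{Compactness and the Lower Bound}

In this section we assume the hypotheses of Theorem \ref{thm:lower} and pass
to subsequences without comment. Put
$\Theta(s)=\sigma^{-1}\int_{-1}^s\sqrt{2F}$. Then $\Theta(\phi_\eps)$ is
bounded in $BV$, and the usual Modica--Mortola argument gives a set $D$ with
$\phi_\eps\to2\one_D-1$ and $\Theta(\phi_\eps)\to\one_D$ in $L^1$. The function
$\hat u(x)=\phi_\eps(\eps x)$ on $\Omega_\eps=\eps^{-1}\Omega$ satisfies
\begin{equation}\label{basic}
\int e(\hat u)\dd x\le C\eps^{-1},\qquad
\|g(\hat u)\|^2=2\eps W_\eps(\phi_\eps)\le C\eps .
\end{equation}
Here $\|\cdot\|$ is the $L^2$ norm, integrals in $x$ are over $\Omega_\eps$,
and constants do not depend on $\eps$.

\subsection{Uniform estimates}

The conservation laws involve derivatives of all orders, so we first replace
$\hat u$ by a smooth function.

\begin{lemma}\label{smooth}
There is a smooth function $u=u_\eps$ with
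$\|u-\hat u\|_{H^2}\le C\sqrt\eps$ such that, with $g=g(u)$ and for every $N$,
\[
\|g\|_{H^N}\le C_N\sqrt\eps,\qquad |u|\le1+C\sqrt\eps,\qquad\|u\|_{C^N}\le C_N .
\]
\end{lemma}

\begin{proof}
Let $\Pi$ be the projection onto the Fourier modes with
$|\xi|^2\le2\|f'\|_{L^\infty}$. On the range of $I-\Pi$, the map
\[
v\mapsto\Delta^{-1}(I-\Pi)\big(g(\hat u)+f(\hat u+v)-f(\hat u)\big)
\]
is a contraction in $L^2$ with constant $\frac12$. Its fixed point satisfies
$\|v\|_{H^2}\le C\|g(\hat u)\|$. For $u=\hat u+v$ we get $\|g\|\le C\sqrt\eps$
and $g=\Pi g$. This gives the bounds on $g$, and then
$\|g\|_{C^N}\le C_N\sqrt\eps$. The maximum principle bounds $|u|$, and interior
elliptic estimates bound its derivatives.
\end{proof}

Since $f^2\le CF$, the quantities $e$, $T$ and $|\nabla\cdot|^2$ evaluated at
$u$ and at $\hat u$ differ by $O(1)$ in $L^1(\Omega_\eps)$. This is negligible
compared with $\eps^{-1}$. Also $\Theta(u(\cdot/\eps))\to\one_D$ in
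$L^1(\Omega)$. By Lemma \ref{smooth}, every sequence of translates of $u_\eps$
has a subsequence that converges locally smoothly to an entire solution. Set
\[
e_N=F(u)+\sum_{l=1}^N|\nabla^lu|^2,\qquad
d(x)=\operatorname{dist}\big(x,\{|u|\le\tfrac34\}\big).
\]

\begin{lemma}\label{tails}
For $R\ge8$ we have
\[
\eps\int e_N\le C_N,\qquad\eps\,|\{d\le R\}|\le CR^2,\qquad
\eps\int_{\{d>R\}}e_N\le C_N(R^{-2}+\eps^2).
\]
\end{lemma}

\begin{proof}
Since $\nabla u$ is bounded, a unit ball centered in $\{|u|\le\frac34\}$
contains energy at least $c>0$. The second estimate follows by a covering
argument. Next, take a Lipschitz function $\chi$ that vanishes on
$\{d\le R/4\}$, equals $1$ on $\{d\ge R/2\}$ and has $|\nabla\chi|\le4/R$. On
its support, $r=u-\operatorname{sgn}u$ satisfies $f(u)r\ge r^2/2$, and $r^2$ is
comparable to $F(u)$. Testing $g=-\Delta u+f(u)$ with $\chi^2r$ gives
\[
\int\chi^2e_1\le CR^{-2}\int F(u)+C\|g\|^2 .
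\]
This and \eqref{basic} prove the first and third estimates for $N=1$. For
larger $N$, apply interior estimates on unit balls to
$(-\Delta+f'(u))\nabla u=\nabla g$ and sum.
\end{proof}

We now show that almost all the energy lies near kinks.

\begin{lemma}\label{good}
Fix $R\ge8$, $L\ge R+1$, $N$ and $\delta>0$. Call $x$ \emph{good} if
$u(x+\cdot)$ is within $\delta$ of a kink in $C^N(B_L)$. Then
\[
\eps\,\big|\{x:\ d(x)\le R,\ x\text{ is not good}\}\big|\to0 .
\]
\end{lemma}

\begin{proof}
Write $T=T(u)$, so that $\det T=F(u)^2-\frac14|\nabla u|^4$. We expand
$\int\det T$ in Fourier series. For each mode $\xi\ne0$ we use an orthonormal
frame whose first vector is $\xi/|\xi|$. In that frame the mode contributes
$\operatorname{Re}(\hat T_{11}\overline{\hat T_{22}})-|\hat T_{12}|^2$, which
is at most $2|\hat T||\hat T\xi|/|\xi|$ in absolute value. The zero mode
contributes $O(\eps^2\|T\|_{L^1}^2)=O(1)$. Hence
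\[
\Big|\int\det T\Big|\le C\|T\|\,\|g\nabla u\|_{\dot H^{-1}}+C .
\]
We have $\|T\|\le C\eps^{-1/2}$. The Sobolev inequality on $\Omega_\eps$ gives
\[
\|g\nabla u\|_{\dot H^{-1}}\le C\eps^{-1/2}\|g\nabla u\|_{L^{4/3}}
\le C\eps^{-1/2}\|g\|\,\|\nabla u\|_{L^4}\le C\eps^{-1/4}.
\]
Thus $\eps\int\det T\to0$.

By compactness and Lemma \ref{modica}, $\det T\ge-o(1)$ uniformly. Also
$|\det T|\le Ce_1$. Splitting $\Omega_\eps$ into $\{d\le R'\}$ and $\{d>R'\}$,
with $R'$ large, Lemma \ref{tails} shows that $\eps\int(\det T)_-\to0$.
Therefore
\begin{equation}\label{det}
\eps\int|\det T|\to0 .
\end{equation}
There is $c>0$ such that, for small $\eps$, $\int_{B_{R+1}(x)}|\det T|\ge c$
whenever $d(x)\le R$ and $x$ is not good. Otherwise a sequence of translates
would converge to an entire solution that is not a kink, but for which
$\det T=0$ at a point where $|u|\le\frac34$. This contradicts Lemma
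\ref{modica}. The claim follows from \eqref{det} and Fubini's theorem.
\end{proof}

If $x$ is good, $d(x)\le R$ and $\delta$ is small, the kink
$H(n\cdot y+z)$ close to $u(x+y)$ has
\begin{equation}\label{zbound}
|z|\le R+C_0,\qquad C_0=H^{-1}(7/8).
\end{equation}

\subsection{The transport equation}

A \emph{density} is a continuous function $j$ of the $N$-jet
$(u,\dots,\nabla^Nu)$, for some $N\ge1$, such that $|j|\le Ce_N$ on bounded
sets of jets with $|u|\le\frac54$. We write $j(z,n)$ for its value on the kink
$H(n\cdot x+z)$ at $x=0$, and put $\bar j(n)=\int_\R j(z,n)\dd z$.

\begin{lemma}\label{limit}
There is a finite measure $\nu^+$ on $\Omega\times S^1$ such that, for every
density $j$ and every $\rho\in C(\Omega)$,
\[
\eps\int\rho(\eps x)\,j\dd x\to\int\rho(x)\,\bar j(n)\dd\nu^+ .
\]
\end{lemma}

\begin{proof}
Let $\Lambda_\eps$ be the image of the measure $\eps\dd x$ on $\{|u|<1\}$ under
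$x\mapsto(\eps x,u,\dots,\nabla^Nu)$. By \eqref{basic}, its mass on
$\{|u|\le1-\alpha\}$ is bounded for each $\alpha>0$. So $\Lambda_\eps$
converges vaguely to a measure $\Lambda$. By Lemmas \ref{tails} and
\ref{good}, $\Lambda$ is concentrated on jets of kinks. These are parametrized
by $(z,n)$, which is determined by $(u,\nabla u)$. Thus $\Lambda$ is a measure
on $\Omega\times\R\times S^1$ that does not depend on $N$.

The same lemmas and \eqref{zbound} show that
$\limsup_\eps\eps\int_{\{|u|>1-\alpha\}}e_N\to0$ as $\alpha\to0$. Hence
$\eps\int\rho(\eps x)j\dd x\to\int\rho\,j(z,n)\dd\Lambda$ for every density.

Given $\beta\in C_c^\infty(\R\times S^1)$, choose a smooth field
$X(u,\nabla u)$, compactly supported in $\{|u|<1,\nabla u\ne0\}$, that equals
$\beta(z,n)n$ on kinks. Then $\Div X$ is a density, and it equals
$\partial_z\beta$ on kinks. For smooth $\rho$,
\[
\eps\int\rho(\eps x)\Div X\dd x=-\eps^2\int\nabla\rho(\eps x)\cdot X\dd x\to0 .
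\]
So $\partial_z\Lambda=0$, that is, $\Lambda=\mathrm dz\otimes\nu^+$. Taking
$j=e(u)$, for which $\bar j=\sigma$, shows that $\nu^+$ is finite.
\end{proof}

The next lemma is the only place where the cosine form of $F$ is used. It is
proved in the appendix.

\begin{lemma}[Conservation laws]\label{laws}
For every odd $m\ge1$ there are smooth functions $Q_m\in\mathbb C$ and
$J_m\in\mathbb C^2$ of a finite jet such that, for all smooth $u$ with
$|u|\le\frac54$,
\begin{equation}\label{law}
g(u)\,Q_m=\Div J_m .
\end{equation}
The function $|Q_m|^2$ and the components of $J_m$ are densities. On kinks,
$J_m$ is a complex multiple of $\tau$, and
\[
Q_m=e^{-im\vartheta}H'(z),\qquad\bar J_m=\frac{\sigma}{im}e^{-im\vartheta}\,\tau .
\]
\end{lemma}

Let $\iota(x,\vartheta)=(x,\vartheta+\pi)$ be the reversal of direction, and
set $\nu=\nu^++\iota_\#\nu^+$.

\begin{lemma}\label{transport}
There is $k\in L^2(\nu)$ such that
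\begin{equation}\label{liou}
\int\big(\tau\cdot\nabla_x\psi+k\,\partial_\vartheta\psi\big)\dd\nu=0
\qquad\forall\,\psi\in C^\infty(\Omega\times S^1).
\end{equation}
\end{lemma}

\begin{proof}
Where $\nabla u\ne0$, let $\vartheta$ be the angle of $\nabla u$. The images of
the measures $-g|\nabla u|\dd x$ under $x\mapsto(\eps x,\vartheta)$ have
bounded mass. By the Cauchy--Schwarz inequality and Lemma \ref{limit}, their
weak limit is a bounded functional on $L^2(\nu^+)$. We write it as
$\sigma k^+\nu^+$ with $k^+\in L^2(\nu^+)$.

The density $\big|Q_m-e^{-im\vartheta}|\nabla u|\big|^2$ vanishes on kinks, so
its integral is $o(\eps^{-1})$. Since $\|g\|\le C\sqrt\eps$, we obtain
\[
-\int gQ_m\,\rho(\eps x)\dd x\to\sigma\int k^+e^{-im\vartheta}\rho\dd\nu^+ .
\]
By \eqref{law}, the left-hand side equals
$\eps\int J_m\cdot\nabla\rho(\eps x)\dd x$, which converges to
$\frac\sigma{im}\int e^{-im\vartheta}\tau\cdot\nabla\rho\dd\nu^+$. Hence
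$\int(\tau\cdot\nabla_x\psi+k^+\partial_\vartheta\psi)\dd\nu^+=0$ for
$\psi=\rho e^{-im\vartheta}$. By conjugation and Fourier expansion, this holds
for all smooth $\psi$ with $\psi\circ\iota=-\psi$.

Define $k\in L^2(\nu)$ by $k\nu=k^+\nu^+-\iota_\#(k^+\nu^+)$. Then
\eqref{liou} holds for these $\psi$. If $\psi\circ\iota=\psi$, the integrand in
\eqref{liou} is odd under $\iota$, and the integral vanishes.
\end{proof}

\subsection{Identification of the curves}

We next show that $\nu$ has integer multiplicity, by counting crossings along
lines.

\begin{lemma}\label{slices}
The restriction of $\tau_1\nu$ to $\{\tau_1>0\}$ equals
$\mathrm dt\otimes\lambda_t$, where $t=x_1$. For a.e.\ $t$, the measure
$\lambda_t$ is a finite sum of unit Dirac masses at points $(y,n)$, with
repetitions allowed. The function $\one_D(t,\cdot)$ jumps exactly at those $y$
that occur an odd number of times. The same holds with $x_1$ and $x_2$
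exchanged.
\end{lemma}

\begin{proof}
Let $j$ be either $\partial_2\Theta(u)$ or the first component of some $J_m$.
These are countably many densities, and each satisfies $|j|\le C|n_2|e_N$ on
kinks. Note that $|n_2|=|\tau_1|$. For $\chi\in C^1(\R/\mathbb Z)$ put
\[
P_\eps(t)=\int j(t/\eps,x_2)\,\chi(\eps x_2)\dd x_2 .
\]

\textit{First step}. We construct finite sets $Z_\eps(t)$ of pairs $(y,n)$ such
that, for all these $j$ and $\chi$,
\begin{equation}\label{count}
\int_0^1\sum_{Z_\eps(t)}\frac1{|n_2|}\dd t\le C,\qquad
\int_0^1\Big|P_\eps(t)-\sum_{Z_\eps(t)}\chi(y)\frac{\bar j(n)}{|n_2|}\Big|\dd t\to0 .
\end{equation}
Fix a small $\alpha>0$ and finitely many of the densities. Put $R=1/\alpha$ and
$L=10R/\alpha$. Take $N$ large and then $\delta$ small, depending on these
choices. Call a zero $x$ of $u$ a \emph{crossing} if $u(x+\cdot)$ is within
$\delta$ in $C^N(B_L)$ of a kink with $|n_2|\ge\alpha$. Let $Z_\eps(t)$ consist
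of the pairs $(\eps x_2,\nabla u/|\nabla u|)$ at the crossings with
$x_1=t/\eps$.

Let $I_x$ be the vertical segment of half-length $3R/\alpha$ centered at a
crossing $x$. These segments are disjoint. Comparison with the kink gives
\[
\int_{I_x}e(u)\dd x_2\ge\frac\sigma{2|n_2|},\qquad
\int_{I_x}j\dd x_2=\frac{\bar j(n)}{|n_2|}+O(\alpha).
\]
The first inequality yields the first bound in \eqref{count}.

It remains to estimate $\eps\int|j|$ outside these segments. The set $\{d>R\}$
contributes $O(\alpha^2)+o(1)$. The points with $d\le R$ that are not good in
the sense of Lemma \ref{good}, with radius $2L$, contribute $o(1)$. At each
remaining point the nearby kink has $|n_2|<\alpha$, since otherwise
\eqref{zbound} would put the point on some $I_x$. Such points contribute
$O(\alpha)$ if $\delta$ is small enough. Thus the second integral in
\eqref{count} is $O(\alpha)+o(1)$. A diagonal choice of the parameters proves
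\eqref{count}.

\textit{Second step}. Let $j$ be the first component of $J_m$. By \eqref{law},
\[
\|P_\eps'\|_{L^1(0,1)}\le C\|g\|\,\|Q_m\|+C\eps\int|J_m|\le C .
\]
Hence $P_\eps$ converges strongly in $L^1(0,1)$. By Lemma \ref{limit}, its
limit is the density of the $x_1$-marginal of
$\frac\sigma{im}\chi(x_2)e^{-im\vartheta}\tau_1\nu^+$. As
$e^{-im\vartheta}\tau_1$ is even under $\iota$, we may replace $\nu^+$ by the
restriction of $\nu$ to $\{\tau_1>0\}$. The case $m=1$, $\chi=1$ shows that the
marginal of $\tau_1^2\nu$ is absolutely continuous. So the disintegration
$\mathrm dt\otimes\lambda_t$ exists.

Let $\chi$ range over a countable dense set. We may assume that the
convergence in \eqref{count} and that of $P_\eps$ hold for a.e.\ $t$. By
Fatou's lemma, for a.e.\ $t$ there is a further subsequence on which
$\sum_{Z_\eps(t)}|n_2|^{-1}$ is bounded. Replace $n$ by $-n$ where $\tau_1<0$.
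Then the points of $Z_\eps(t)$ converge, along a subsequence, to finitely many
points $(y_l,\vartheta_l)$ with $\tau_1>0$, and
\[
\int\chi(y)e^{-im\vartheta}\dd\lambda_t=\sum_l\chi(y_l)e^{-im\vartheta_l}
\qquad\text{for all odd }m .
\]
These moments determine a measure on $\{\tau_1>0\}$. So
$\lambda_t=\sum_l\delta_{(y_l,\vartheta_l)}$.

Finally, for $j=\partial_2\Theta(u)$ we have $\bar j/|n_2|=\pm1$. Then
\eqref{count} gives $\partial_2\one_D(t,\cdot)=\sum_l\pm\delta_{y_l}$, which
proves the parity statement.
\end{proof}

\textbf{Proof of Theorem \ref{thm:lower}}.

\textit{First step: oriented curves}. By \eqref{liou}, the $1$-current
$S=(\tau,k)\nu$ on $\Omega\times S^1$ has finite mass and no boundary. Its
slices by $x_1$ are $\lambda_t-\iota_\#\lambda_t$, and similarly for $x_2$.
Since $\tau$ never vanishes, Lemma \ref{slices} shows that $\nu$ is carried by
the atoms of these slices. By Lemma \ref{currents}(1), $S$ is rectifiable. Its
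multiplicity equals the weight of the atoms, so it is an integer.

Decompose $S$ into closed curves by Lemma \ref{currents}(2). Since the lengths
add up to the mass, each curve follows the direction $(\tau,k)$ almost
everywhere. Its projection to $\Omega$ therefore has positive speed almost
everywhere. In the arclength of the projection we have $x'=\tau$ and
$\vartheta'=k$. Thus the projections are closed $H^2$ curves, and $\nu$ is the
sum of their arclength measures lifted to $\Omega\times S^1$. The sum of
$\int(1+\kappa^2)\dd s$ over these curves is $\int(1+k^2)\dd\nu<\infty$. Each
term is at least $1$, because a closed curve in $\Omega$ has length at least
$1$ or total curvature at least $2\pi$. So the curves form a system $\Gamma'$.

\textit{Second step: removing the orientation}. The system $\Gamma'$ covers the
interface twice, once in each direction. Only finitely many of its branches
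pass through a given point. Hence every point has a neighborhood in which no
tangent of $\Gamma'$ is orthogonal to some fixed unit vector. Choose a square
grid so fine that each closed cell $Q$ has such a vector $v_Q$.

After a generic translation of the grid, the curves avoid its vertices and
cross its lines transversally, at finitely many points. Moreover, since the
slices are $\lambda_t-\iota_\#\lambda_t$, at each such point $x$ the numbers of
passages with tangents $\tau$ and $-\tau$ are equal.

In each cell keep the arcs on which $\tau\cdot v_Q>0$. At a point of a common
side, and for a given tangent line, the two adjacent cells then contain equally
many kept arcs ending there. Join these arcs in pairs, reversing them if
necessary. This produces finitely many closed curves that are $C^1$ and
piecewise $H^2$, hence a system $\Gamma$. The lift of $\Gamma$ together with
its reversal is $\nu$.

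Lemma \ref{limit} with $j=e(u)$ now gives the convergence of the energy
measures. By Lemma \ref{slices}, the reduced boundary of $D$ and the set
covered an odd number of times by $\Gamma$ have the same intersection with
almost every horizontal and vertical line. Both sets are rectifiable, so they
agree $\mathcal H^1$-a.e. Thus $\Gamma$ bounds $D$.

\textit{Third step: the curvature}. Let $X\in C^1(\Omega;\R^2)$. For the
original function $\hat u$ we have
\[
\eps\int T(\hat u):\nabla X(\eps x)\dd x
=-\int g(\hat u)\nabla\hat u\cdot X(\eps x)\dd x .
\]
The left-hand side converges to
$\sigma\int_\Gamma\tau\cdot\partial_sX\dd s=-\sigma\int_\Gamma\vec\kappa\cdot X\dd s$.
By \eqref{basic} and Lemma \ref{limit},
\[
\sigma\Big|\int_\Gamma\vec\kappa\cdot X\dd s\Big|\le
\big(2\liminf W_\eps(\phi_\eps)\big)^{1/2}
\Big(\sigma\int_\Gamma|X|^2\dd s\Big)^{1/2}.
\]
Two $H^2$ arcs have the same curvature vector at $\mathcal H^1$-a.e.\ point of
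their intersection. Hence $\vec\kappa$ is a function of position, and we may
let $X\to\vec\kappa$ in $L^2$ of the arclength measure of $\Gamma$. This gives
$\sigma\int_\Gamma\kappa^2\dd s\le2\liminf W_\eps(\phi_\eps)$.

The proof of Theorem \ref{thm:lower} is complete. \hfill$\square$

\section{Recovery Sequences}

The following gluing is of the kind used in \cite{Mu,Zw}.

\begin{lemma}\label{glue}
Assume (A1) or (A2). Let $\partial D$ consist of finitely many smooth embedded
closed curves and arcs, each separating $D$ from its complement. Suppose that
they meet only at endpoints of arcs, called junctions, and are straight near
the junctions. Suppose also that the outgoing directions at each junction are
the ends of an entire solution. Then there are $\phi_\eps\to2\one_D-1$ in $L^1$
with
\[
B_\eps(\phi_\eps)\to\sigma\mathcal H^1(\partial D),\qquad
W_\eps(\phi_\eps)\to\frac\sigma2\int_{\partial D}\kappa^2\dd s .
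\]
\end{lemma}

\begin{proof}
In a small disk around a junction $p$, use $\pm u((x-p)/\eps)$, where $u$ is
the entire solution and the sign matches $D$. Outside smaller disks, in a thin
tube around each arc or curve, use $H(r/\eps+b)$. Here $r$ is the signed
distance to the arc, positive in $D$. The function $b$ is smooth, independent
of $\eps$ and constant along normals. Near each junction it equals the offset
of the corresponding end. Elsewhere use $\pm1$.

Join these pieces by a partition of unity independent of $\eps$. On overlaps
they differ by $O(e^{-c/\eps})$ in $C^2$. The disks contribute nothing to
$W_\eps$, apart from these errors, and their energy $B_\eps$ converges to
$\sigma$ times the length of the rays. In the tubes $\nabla r\cdot\nabla b=0$,
so
\[
-\eps\Delta\phi_\eps+\frac{f(\phi_\eps)}\eps
=-H'\Delta r-\eps H'\Delta b-\eps H''|\nabla b|^2 .
\]
As $|\Delta r|=|\kappa|$ on the arc, the stated limits follow.
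\end{proof}

\textbf{Proof of Theorem \ref{thm:gamma} and Corollary \ref{cor}}. Let $\Gamma$
bound $D$. Approximate $\Gamma$ in $H^2$ by smooth systems whose only
self-intersections are transversal double points. Straighten each branch along
a length $\delta$ near each double point, which changes it by
$O(\delta^{1/2})$ in $H^2$. The straight homotopy from $\Gamma$ to the new
system sweeps out a $2$-chain of small area. Modulo $2$ this chain is a set
$D'$ of small area, and the new system bounds $D\triangle D'$.

For $0<\alpha<\pi/2$, the function
\[
u(x)=H\Big(\log\frac{\cos\alpha\,\cosh(x_2\sin\alpha)}{\sin\alpha\,\cosh(x_1\cos\alpha)}\Big)
\]
is the classical four-ended solution for (A1), see \cite{LW}. Its ends lie
along the lines $|x_2|\sin\alpha=|x_1|\cos\alpha$, so every crossing angle
occurs. Lemma \ref{glue} and a diagonal argument give \eqref{recov}. Together
with Theorem \ref{thm:lower}, this proves the $\Gamma$-convergence.

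In Corollary \ref{cor}, the penalty on $B_\eps$ dominates $\eta B_\eps$. Hence
$W_\eps+B_\eps$ is bounded along minimizers, and Theorem \ref{thm:lower}
applies. Comparison with the recovery sequence of an arbitrary pair
$(D,\Gamma)$ shows that the limit is a minimizer. \hfill$\square$

\section{The Quartic Potential}

In this section we assume (A2). The operator $\mathcal L=-\partial_z^2+f'(H)$
has the simple eigenvalues $0$ and $\frac32$, and its remaining spectrum is
$[2,\infty)$. The kernel is spanned by $H'$. We denote by $\psi_1$ a normalized
eigenfunction for $\frac32$; this is the internal mode. Fix the constants
\[
\mu=\sqrt{3/2}\ <\ \mu_1=1.3\ <\ \mu_2=1.35\ <\ 0.99\sqrt2 .
\]

\subsection{Solutions near three lines}

The end-to-end construction of Kowalczyk, Liu, Pacard and Wei glues four-ended
solutions placed at the vertices of a large triangle. We need only the
following qualitative consequences of it.

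\begin{proposition}[\cite{KLPW}]\label{klpw}
For a dense set of triangles, with $\Sigma$ the union of the three lines
containing the sides, there are six-ended solutions $u_a$, $a\to\infty$, with
these properties.
\begin{itemize}
\item[(1)] The zero set of $u_a$ lies within distance $o(a+|x|)$ of $a\Sigma$,
and the ends converge to the six directions of $\Sigma$.
\item[(2)] For each vertex of $a\Sigma$, the translates of $u_a$ to suitable
points within $o(a)$ of it converge locally smoothly to a four-ended solution.
\item[(3)] For each $\delta>0$, along each side and at distance at least
$\delta a$ from the vertices, the zero set is a single curve. The translates of
$u_a$ to points of this curve converge locally smoothly to a kink parallel to
that side.
\end{itemize}
\end{proposition}

Fix such a triangle, with base $[-\frac12,\frac12]\times\{0\}$, apex in the
upper half-plane, and base angles slightly less than $\pi/2$. Label the sides
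$0,1,2$ cyclically, starting with the base, and let $t_0,t_1,t_2$ be their unit
directions in this cyclic order. We write $u=u_a$. The symbol $O^*(X)$ denotes
a quantity bounded by $e^{o(a)}X$. Since $f'(\pm1)=2$, the standard comparison
argument gives
\begin{equation}\label{decay}
\big|\nabla^l(1-u^2)\big|\le C_{l,c}\,e^{-c\operatorname{dist}(x,\{u=0\})}
\qquad\text{for every }c<\sqrt2 .
\end{equation}

We draw three cuts from the point $(0,a)$ to infinity. Cut $0$ goes vertically
down. For $i=1,2$, cut $i$ crosses side $i$ orthogonally and continues for a
distance $a/2$. It then goes to infinity in the direction $(\pm1,1)$ pointing
away from the triangle. The \emph{force} in side $i$ is
\[
\Phi_i=\int_{\text{cut }i}T(u)\mathbf N\dd s ,
\]
where the unit normal $\mathbf N$ points along $t_i$ at the crossing. By
Proposition \ref{klpw} and \eqref{decay}, the integral converges and
$\Phi_i=\sigma t_i+o(1)$. The next lemma says that the tension in the short
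side differs from $\sigma$ by much more than the tension in the long sides.

\begin{lemma}\label{force}
For $i=1,2$ we have $|\Phi_i|=\sigma+O^*(e^{-\mu_2a})$. On the other hand,
$\big||\Phi_0|-\sigma\big|\ge e^{-\mu_1a}$ for large $a$.
\end{lemma}

\begin{proof}
\textit{First step: localization}. Fix $i$. Take Cartesian coordinates $(x,y)$
centered where cut $i$ meets side $i$, with the $x$-axis along $\Phi_i$. Put
\[
b=a/2\ \text{ if }i=0,\qquad b=a\ \text{ if }i=1,2,\qquad
\ell(x)=\min\{a/2,\ b-|x|\}.
\]
We consider only $x$ with $\ell(x)\ge\delta_aa$, where $\delta_a\to0$ slowly
enough to dominate the errors in Proposition \ref{klpw}. As the base angles are
close to $\pi/2$, the points with $|y|=0.99\ell$ are at distance at least
$0.99\ell-o(a)$ from the zero set. The rest of the cut, outside the region
$|y|\le0.99\ell$, is at distance at least $0.99a/2-o(a)$ from the zero set, and
this distance grows linearly at infinity.

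We may assume that $u>0$ above the side. Cut off $u$ in a layer of unit width
near $|y|=0.99\ell$, to obtain a function $w$ equal to $u$ inside and to
$\operatorname{sgn}y$ outside. By \eqref{decay}, $G=\Delta w-f(w)$ has norm
$O(e^{-\mu_2\ell})$ in $L^2(\mathrm dy)$. Since $\Div T(u)=0$, we also have
\begin{align}
\int w_xw_y\dd y&=O(e^{-2\mu_2\ell}),\label{mom}\\
\int\big(\tfrac12w_y^2-\tfrac12w_x^2+F(w)\big)\dd y
&=|\Phi_i|+O(e^{-2\mu_2\ell}).\label{ham}
\end{align}

\textit{Second step: decay along the side}. In the rest of the proof, norms and
inner products are those of $L^2(\mathrm dz)$. By Proposition \ref{klpw}(3),
\eqref{decay} and the implicit function theorem, we can write
\[
w(x,y)=H(z)+v(x,z),\qquad z=y-h(x),\qquad(v,H')=0 .
\]
All derivatives of $h$, and the norms of $v$ and all its derivatives, are
$o(1)$. The equation becomes
\begin{equation}\label{veq}
v_{xx}-\mathcal Lv=3Hv^2+v^3+h''(H'+v_z)+2h'v_{xz}-(h')^2(H''+v_{zz})+G,
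\end{equation}
and \eqref{mom} gives
\begin{equation}\label{slope}
h'\,\|H'+v_z\|^2=(v_x,v_z)+O(e^{-2\mu_2\ell}).
\end{equation}
Test \eqref{veq} with $v$. The term containing $h''$ vanishes. For the others
we use \eqref{slope}, the identity $(v_{xz},v)=-(v_x,v_z)$, and the bounds
$(\mathcal Lv,v)\ge\mu^2\|v\|^2$ and $(\mathcal Lv,v)\ge c\|v\|_{H^1}^2$. This
yields
\[
(v_{xx},v)\ge(\mu^2-o(1))\|v\|^2-Ce^{-\mu_2\ell}\|v\| .
\]
Hence $\|v\|''\ge(\mu^2-o(1))\|v\|-Ce^{-\mu_2\ell}$ wherever $v\ne0$. The
maximum principle gives
\begin{equation}\label{vdecay}
\|v\|=O^*\big(e^{-\mu(b-|x|)}+e^{-\mu_2a/2}\big).
\end{equation}
Since derivatives of all orders are bounded, interpolation on unit intervals in
$x$ gives the same estimate for each derivative of $v$. By \eqref{slope} and
interpolation, $h'$ and $h''$ obey the square of this estimate. Expanding
\eqref{ham} at $x=0$, we find
\begin{equation}\label{tension}
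|\Phi_i|-\sigma=\tfrac12(\mathcal Lv,v)-\tfrac12\|v_x\|^2+O^*(e^{-\mu_2a}).
\end{equation}
For $i=1,2$, \eqref{vdecay} at $x=0$ now proves the first assertion.

\textit{Third step: the internal mode}. Let $i=0$, so that $\ell=a/2-|x|$ and
$\|v\|=O^*(e^{-\mu\ell})$. As $2\mu>\mu_2$, the right-hand side of \eqref{veq}
is $O^*(e^{-\mu_2\ell})$. Write $v=s(x)\psi_1+v^\perp$, where $v^\perp$ is
orthogonal to $H'$ and $\psi_1$. We have
$(\mathcal Lv^\perp,v^\perp)\ge2\|v^\perp\|^2$ and $\mu_2<\sqrt2$. So the
argument of the second step bounds $v^\perp$ and its derivatives by
$O^*(e^{-\mu_2\ell})$.

Moreover, $s''-\mu^2s=O^*(e^{-\mu_2\ell})$. Define $s_\pm$ by $s(0)=s_++s_-$
and $s'(0)=\mu(s_+-s_-)$. Then $s_\pm=O^*(e^{-\mu a/2})$. Integrating outward
from $x=0$ and using $\mu_2>\mu$, we get
\begin{equation}\label{seq}
s(x)=s_+e^{\mu x}+s_-e^{-\mu x}+O^*(e^{-\mu_2\ell}),
\end{equation}
and likewise for $s'$. Thus \eqref{tension} reads
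\begin{equation}\label{product}
|\Phi_0|-\sigma=2\mu^2s_+s_-+O^*(e^{-\mu_2a}).
\end{equation}

\textit{Fourth step: the internal mode is excited}. Put $\zeta=H^{-1}(u)$ and
$q=1-|\nabla\zeta|^2$. By Lemma \ref{modica}, $q\ge0$. The equation for $u$
becomes $\Delta\zeta=-\sqrt2\,uq$. Bochner's identity then gives, on the whole
plane,
\[
\mathcal Mq:=-\Delta q+2\sqrt2\,u\nabla\zeta\cdot\nabla q
+2(1-u^2)|\nabla\zeta|^2q=2|\nabla^2\zeta|^2\ge0 .
\]
The coefficients of $\mathcal M$ are bounded. By Proposition \ref{klpw}(2) and
Lemma \ref{modica}, $q\ge c>0$ on a ball of fixed radius within $o(a)$ of each
vertex. A chain of weak Harnack inequalities shows that $q\ge e^{-o(a)}$ at all
points within $o(a)$ of a vertex.

The one-dimensional form of $\mathcal M$ is
$\mathcal M_0=-\partial_z^2+2\sqrt2H\partial_z+2(1-H^2)$. A direct computation
gives
\[
\mathcal M_0\big(\cosh(z/\sqrt2)\,\chi\big)
=\cosh(z/\sqrt2)\big(-\chi''+\sqrt2H\chi'+\tfrac32\chi\big).
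\]
The operator $-\partial_z^2+\sqrt2H\partial_z$ is symmetric for the integrable
weight $1-H^2$, so its first Dirichlet eigenvalue on $(-R,R)$ tends to $0$ as
$R\to\infty$. Hence the first Dirichlet eigenvalue $\lambda_R$ of
$\mathcal M_0$ tends to $\mu^2$. Fix $R$ and $p>1$ with $p\lambda_R<\mu_1^2$,
and let $\omega>0$ be the eigenfunction. Then
\[
\mathcal M_0(\omega^p)\le p\lambda_R\,\omega^p-p(p-1)\omega^{p-2}(\omega')^2 .
\]
In the strip $\{|\zeta|<R\}$ along the base, $\nabla\zeta=(0,1)+o(1)$ and
$\nabla^2\zeta=o(1)$. The resulting errors are
$o(1)(\omega^p+\omega^{p-2}(\omega')^2)$. Therefore
$e^{\mu_1(x-a/2)}\omega(\zeta)^p$ is a subsolution for $\mathcal M$ in this
strip. It vanishes on the long sides and is $O^*(e^{-\mu_1a})$ at the left end.
Since positive constants are supersolutions, the maximum principle gives
\[
q\ge e^{-\mu_1a/4-o(a)}\qquad\text{at the point }x=a/4,\ y=h(a/4).
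\]
At this point we also have $q=1-|\nabla u|^2/(2F(u))$, which vanishes on kinks.
It is therefore bounded by $C(|v|+|\nabla v|+|h'|)$, and \eqref{seq} yields
\[
q\le C|s_+|e^{\mu a/4}+O^*(e^{-\mu_2a/4}).
\]
As $\mu_1<\mu_2$, we conclude that $|s_+|\ge e^{-(\mu+\mu_1)a/4-o(a)}$. The
same argument at the other vertex gives the same bound for $s_-$. Since
$(\mu+\mu_1)/2<\mu_1<\mu_2$, the second assertion follows from
\eqref{product}.
\end{proof}

\subsection{Unpaired ends}

\textbf{Proof of Theorem \ref{thm:quartic}}. (a) Suppose that, for a sequence
$a\to\infty$, the ends of $u_a$ are $\pm t_0',\pm t_1',\pm t_2'$, where
$t_i'\to t_i$. The cuts divide the plane into three regions, each containing
one vertex and two ends. The flux of $T(u)$ through an end $e$ is $\sigma e$
(cf.\ \cite{Gui}). Apply the divergence theorem in the region containing the
vertex between sides $i$ and $i+1$, with indices modulo $3$. This gives
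\[
\sigma(t_i'-t_{i+1}')-\Phi_i+\Phi_{i+1}=0 .
\]
So the vector $V=\Phi_i-\sigma t_i'$ does not depend on $i$, and $V=o(1)$. By
Lemma \ref{force},
\[
2\sigma\,t_i'\cdot V+|V|^2=O^*(e^{-\mu_2a}),\qquad i=1,2 .
\]
Since $t_1$ and $t_2$ are linearly independent, $V=O^*(e^{-\mu_2a})$. Hence
$|\Phi_0|=\sigma+O^*(e^{-\mu_2a})$, which contradicts Lemma \ref{force}. Thus,
for large $a$, some end $e$ of $u_a$ is such that $-e$ is not an end.

(b) By \cite{KLP}, four-ended solutions exist for every crossing angle. So the
construction of Section 4 gives $\Gamma\text{-}\limsup E_\eps\le\mathcal E$.

Let $e_1,\dots,e_6$ be the ends of the solution in (a), in cyclic order. From a
point $x_0\in\Omega$ draw six short segments in these directions. Join them in
consecutive pairs by three disjoint smooth arcs, and let $D$ be the union of
the three resulting petals. By Lemma \ref{glue},
$\Gamma\text{-}\limsup E_\eps$ is finite at $2\one_D-1$.

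Suppose that finitely many closed regular $C^1$ curves bound $D$. They pass
through $x_0$ finitely many times. Each passage meets a small circle around
$x_0$ exactly twice, near two opposite directions. Hence the numbers of
intersections near $e$ and near $-e$ are equal. For almost every small radius,
the first number is odd and the second is even, because $\partial D$ has a ray
in direction $e$ and none in direction $-e$. This is a contradiction.

The proof of Theorem \ref{thm:quartic} is complete. \hfill$\square$

\section{Appendix: The Conservation Laws}

We prove Lemma \ref{laws}. The derivation from the B\"acklund transformation is
classical, see \cite{SCM}. We give it because we need the identity for
functions that are not solutions, together with its constants on kinks.

\textit{(1) The identity}. Put $U=\pi(u+1)$, so that $\Delta U-\sin U=-\pi g$.
Let $\partial=\partial_1-i\partial_2$ and $\bar\partial=\partial_1+i\partial_2$,
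so that $\partial\bar\partial=\Delta$. Define formal power series $V$ and $Y$ in
$\lambda$, without constant term, by
\[
\sin V=\lambda\,\partial(V-U),\qquad Y\cos V=\sin V-\lambda\,\partial Y .
\]
Their coefficients are determined recursively and are polynomials in
$\partial U,\partial^2U,\dots$. Set $Z=\bar\partial V-\lambda\sin(V-U)$.
Differentiation gives
\begin{align*}
\partial Z-\lambda^{-1}Z\cos V&=\Delta U-\sin U,\\
\bar\partial(\lambda^{-1}\cos V)-\partial\big(\lambda\cos(V-U)\big)
&=-\lambda^{-1}Z\sin V .
\end{align*}
Combining these with the equation for $Y$, we obtain
\begin{equation}\label{gen}
-\pi gY=\partial\big(YZ+\lambda(1-\cos(V-U))\big)
+\bar\partial\big(\lambda^{-1}(\cos V-1)\big).
\end{equation}
Let $Y_m$ be the coefficient of $\lambda^m$ in $Y$, and put $Q_m=-Y_m/\pi$. The
corresponding coefficient of \eqref{gen} is \eqref{law}, which defines $J_m$.

The series $V$, $Y$ and $Z$ vanish at the constant states $u=\pm1$ and change
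sign under $u\mapsto-u$. Hence $Q_m$ vanishes at these states, while $J_m$
vanishes there to second order and is even in $u$. In particular, $|Q_m|^2$ and
the components of $J_m$ are densities.

\textit{(2) The value of $Q_m$ on kinks}. The linear part of $Y$ is
$-\lambda(1-\lambda^2\partial^2)^{-1}\partial U$. So for odd $m$, $Q_m$ is
$\partial^mu$ plus terms of higher degree. Let $u$ be a kink and let
$\chi\in C_c^\infty$. By \eqref{law}, the integral of $gQ_m$ evaluated at
$u+t\chi$, over a ball containing the support of $\chi$, does not depend on
$t$. Differentiating at $t=0$ gives $(-\Delta+f'(u))Q_m=0$. Since $Q_m$ is a
bounded function of $z$, it is a multiple of $H'$. On a kink we have
$\partial=e^{-i\vartheta}\partial_z$, and $H'(z)\sim ce^z$ as $z\to-\infty$.
Comparing the terms of order $e^z$ shows that $Q_m=e^{-im\vartheta}H'$.

\textit{(3) The value of $\bar J_m$}. On a kink, $\Div J_m=0$ and $J_m$ decays,
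so $J_m\cdot n=0$. Thus $\bar J_m=\beta(\vartheta)\tau$ for a continuous
function $\beta$. Since $J_m$ is even in $u$ and $H$ is odd, we have
$\beta(\vartheta+\pi)=-\beta(\vartheta)$.

Now take $u=H(|x|-R)$, for which $g=-H'/|x|$. Multiply \eqref{law} by a smooth
function $\chi$ of the polar angle, integrate over $R/2<|x|<2R$, and let
$R\to\infty$. This gives
\[
\int_0^{2\pi}\beta\chi'\dd\vartheta
=\sigma\int_0^{2\pi}e^{-im\vartheta}\chi\dd\vartheta .
\]
Hence $\beta=\frac\sigma{im}e^{-im\vartheta}$ up to a constant. The constant is
zero because $\beta(\vartheta+\pi)=-\beta(\vartheta)$. \hfill$\square$

\end{document}
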